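# The Fock–Thomas conjecture: Hitchin components are equivariant vector bundles over Teichmüller space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every split real simple group and every closed surface of genus at least two, we construct a canonical mapping class group equivariant diffeomorphism from the bundle of holomorphic differentials of degree at least three over Teichmüller space onto the Hitchin component. This proves, for all $n$, the conjecture of Fock and Thomas that the moduli space of $n$-complex structures is the $\mathrm{PSL}_n(\mathbb R)$ Hitchin component. It also gives every Hitchin component a mapping class group invariant Kähler structure. Both statements were previously known only in rank at most two.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$, Teichmüller space $\mathcal T$ and mapping class group $\mathrm{Mod}$. Let $G$ be the group of real points of a split simple adjoint group, for example $\mathrm{PGL}_n(\mathbb R)$. The principal homomorphism $\iota:\mathrm{PSL}_2(\mathbb R)\to G$ embeds $\mathcal T$ in $\mathrm{Hom}(\Gamma,G)/G$. The component containing it is the Hitchin component $\mathrm{Hit}$.

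Let $2=d_1<d_2\le d_3\le\cdots$ be the degrees of $G$, and let $\mathcal Q\to\mathcal T$ be the bundle with fibre
$$\mathcal Q_X=\bigoplus_{i\ge2}H^0(X,K_X^{d_i}).$$
It is the normal bundle of $\mathcal T$ in $\mathrm{Hit}$ (§2).

### Previous results

Hitchin [H] parametrized $\mathrm{Hit}$ by holomorphic differentials on a fixed Riemann surface, a choice that breaks the symmetry under $\mathrm{Mod}$. Two programmes have aimed at an equivariant description.

Labourie [L1] conjectured that each Hitchin representation has a unique equivariant minimal surface, which would identify $\mathrm{Hit}$ with $\mathcal Q$. This holds in rank two [Lo, L2, L3]. Following work of Marković [M], Sagman and Smillie [SS] showed that it fails in rank at least three and genus at least three.

Fock and Thomas [FT] introduced higher complex structures and conjectured that their moduli space $\hat{\mathcal T}^n$ is canonically isomorphic to the Hitchin component $\mathrm{Hit}_n$ of $\mathrm{PSL}_n(\mathbb R)$. Nolte [N] identified $\hat{\mathcal T}^n$ equivariantly with $\mathcal Q$ and deduced the case $n=3$. Kydonakis, Reid and Thomas [KRT] proposed a gauge-theoretic approach and solved their equation near the Fuchsian locus. Chatzimarkou [C] recently gave a counterexample to their global conjecture. The Fock–Thomas conjecture remained open for every $n\geq4$.

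### New results

Let $\mathfrak a$ be a Cartan subspace, $\alpha_i$ the simple roots, and $\kappa$ the Killing form. Define $x\in\mathfrak a$ by $\alpha_i(x)=1$ for all $i$. For $1\ne\gamma\in\Gamma$ put
$$\phi(a)=\frac{\kappa(a,x)}{\kappa(x,x)},\qquad \ell_\gamma(\rho)=\phi\big(\mathrm{Jor}\,\rho(\gamma)\big),$$
where $\mathrm{Jor}$ is the Jordan projection. On $\mathcal T$, the function $\ell_\gamma$ is hyperbolic length. For $\mathrm{PGL}_n$ it equals $\frac{6}{n^3-n}\sum_i(n+1-2i)\log|\lambda_i|$, where $|\lambda_1|>\dots>|\lambda_n|$ are the moduli of the eigenvalues of $\rho(\gamma)$.

**Theorem A.** *For every $G$ and $\Sigma$ there is a canonical, real-analytic, $\mathrm{Mod}$-equivariant diffeomorphism $\Theta:\mathcal Q\to\mathrm{Hit}$ such that:*

*(i) $\Theta$ is the identity on $\mathcal T$ and induces the identity on its normal bundle;*

*(ii) for all $q\in\mathcal Q$ and all $\gamma$, the function $u\mapsto\ell_\gamma(\Theta(uq))$ is nondecreasing on $[0,\infty)$.*

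*Any smooth equivariant diffeomorphism satisfying (i) and (ii) is isotopic to $\Theta$ through such diffeomorphisms.*

**Theorem B (the Fock–Thomas conjecture).** *For every $n\ge2$ there is a canonical $\mathrm{Mod}$-equivariant diffeomorphism $\hat{\mathcal T}^n\to\mathrm{Hit}_n$.*

**Corollary C.** *Every Hitchin component has a $\mathrm{Mod}$-invariant complex structure making it a holomorphic vector bundle over $\mathcal T$. It carries invariant Kähler metrics for which $\mathcal T$ is totally geodesic and inherits the Weil–Petersson metric. The quotient $\mathrm{Hit}/\mathrm{Mod}$ is an orbifold vector bundle over the moduli space of curves. There are equivariant holomorphic forgetful maps $\mathrm{Hit}_n\to\mathrm{Hit}_{n-1}$.*

**Corollary D.** *The bundle projection $\pi:\mathrm{Hit}\to\mathcal T$ satisfies $\ell_\gamma(\pi(\rho))\le\ell_\gamma(\rho)$ for all $\rho$ and $\gamma$.*

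For $n=3$, Tholozan [T] proved that every Hitchin representation dominates a Fuchsian one. For $n\ge4$ this fails for the Hilbert length [LZ], and Gupta [Gu] proved that every Hitchin representation dominates a self-dual one. The choice of $\phi$ therefore matters.

"Canonical" has the same meaning as in [N]: the map depends on no reference data on $\Sigma$, such as a complex structure, a lamination or a partition of unity. Its definition does involve conventions, namely a way of averaging and a time parametrization. By the last sentence of Theorem A, these do not affect its equivariant isotopy class. We do not claim that $\Theta$ equals the minimal surface parametrization in rank two, or that the Kähler forms above equal Goldman's form.

### Method

A maximal lamination gives a way to scale the non-Fuchsian part of a representation by a factor $t$. Each $\ell_\gamma$ is convex in $t$. Because $\phi$ is Killing-dual to $x$, its derivative vanishes at $t=0$. Hence the velocity at $t=1$ is a vector field along which *all* lengths are nondecreasing. This property survives averaging over laminations. The averaged field is $\mathrm{Mod}$-invariant, and after a time change it is the radial field of a vector bundle structure.

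The infinite products of §5 adapt the shearing and slithering constructions of Bonahon [Bo] and Bonahon–Dreyer [BD]. The convexity argument is Kingman's [Ki]. Gupta [Gu] proved convexity of lengths in Bonahon–Dreyer coordinates for $\mathrm{PSL}_n$. First variations of eigenvalues along $\mathcal T$ were computed in [LW]. The last step uses Euler-like vector fields, as in [BLM]. We prove the versions of these tools that we need.

## 2. Background

Fix Chevalley generators $e_i,f_i$. Let $B^\pm$, $U^\pm$ and $H$ be the corresponding Borel subgroups, unipotent radicals and torus of $G_{\mathbb C}$. Put $A=\exp\mathfrak a$, and let $U^+_{>0}$ be Lusztig's totally positive semigroup. We regard $G_\mathbb C$ as a closed subgroup of $\mathrm{SL}(\mathfrak g_\mathbb C)$.

Write $2x=\sum r_i\alpha_i^\vee$, where $r_i>0$. Define $\iota$ by the $\mathfrak{sl}_2$-triple $\mathsf e=\sum\sqrt{r_i}\,e_i$, $2x$, $\sum\sqrt{r_i}\,f_i$. Let $S=\iota(\mathrm{PSL}_2(\mathbb R))$, with Lie algebra $\mathfrak s$, and let $\mathfrak m=\mathfrak s^\perp$. The splitting $\mathfrak g=\mathfrak s\oplus\mathfrak m$ is $S$-invariant, and $\mathfrak a\cap\mathfrak m=\ker\phi$.

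The element $w=\iota\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ is the standard lift of the longest Weyl element, and $w^2=1$. The form $\phi$ is a convex combination of the simple roots. It is also a combination of the fundamental weights with strictly positive coefficients. For $t\in\mathbb C$ define a linear map of $\mathfrak a_\mathbb C$ by
$$L_t a=ta+(1-t)\phi(a)x.$$
It commutes with the action of $w$.

We use the following known facts.

**(F1)** $\mathrm{Hit}$ is a real-analytic manifold with tangent spaces $H^1(\Gamma,\mathfrak g)$, and $\mathrm{Hom}(\Gamma,G_\mathbb C)$ is smooth at Hitchin representations [H]. Along $\mathcal T$ the tangent space is $H^1(\Gamma,\mathfrak s)\oplus H^1(\Gamma,\mathfrak m)$, and the first summand is tangent to $\mathcal T$. Fix once and for all Kostant's decomposition $\mathfrak m=\bigoplus_{i\ge2}\mathrm{Sym}^{2d_i-2}\mathbb R^2$. The Eichler–Shimura isomorphism then identifies the normal bundle with $\mathcal Q$, analytically and equivariantly.

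**(F2)** A Hitchin representation is Borel Anosov. Its limit map $\xi$ sends each triple of distinct points of $\partial\Gamma$ to a $G$-translate of $(B^+,B^-,u\cdot B^-)$ with $u\in U^+_{>0}$ [L1, FG, GW]. On a small complex neighbourhood of the representation, the limit maps are uniformly Hölder and depend holomorphically on the representation [BCLS, §6].

**(F3)** For any constants $K_\gamma$, the set $\{\rho\in\mathrm{Hit}:\ell_\gamma(\rho)\le K_\gamma\text{ for all }\gamma\}$ is compact. Indeed, $\phi$ is comparable to a norm on the closed Weyl chamber, and the marked Jordan spectrum is a proper function on the character variety [Pa].

**(F4)** If $\rho\in\mathrm{Hit}$ and $\mathrm{Jor}\,\rho(\gamma)\in\mathbb Rx$ for all $\gamma$, then $\rho\in\mathcal T$. Indeed, the Zariski closure of $\rho(\Gamma)$ is reductive, and its semisimple part is either a principal $\mathfrak{sl}_2$ or has real rank at least two [Sa]. Benoist's theorem that the limit cone has nonempty interior [Be] excludes the second case. So $\rho$ is conjugate to a discrete faithful representation into the normalizer $\iota(\mathrm{PGL}_2(\mathbb R))$ of $\mathfrak s$.

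## 3. Scaling a triangle of flags

A *frame* for an ordered pair of transverse flags is an element $F\in G_\mathbb C$ carrying $(B^+,B^-)$ to that pair. A *framed triangle* is a triple $(F_1,F_2,F_3)$ with $F_i\cdot B^+=F_{i+1}\cdot B^-$, indices modulo $3$. It is *positive* if each $F_i^{-1}$ sends the opposite vertex $F_{i+1}\cdot B^+$ into $U^+_{>0}\cdot B^-$.

Let $\mathcal P$ be the smooth variety of framed triangles modulo left multiplication. The *corner matrices*
$$M_{ij}=F_i^{-1}F_jw\qquad(i\neq j)$$
give dominant maps $M_{i,i+1}:\mathcal P\to B^+$ and $M_{i,i-1}:\mathcal P\to B^-$. The right action of $A^3$ preserves positivity, and it can bring any given corner matrix of a positive triangle arbitrarily close to $1$.

**Proposition 1** (Fock–Goncharov, Goncharov–Shen, Ishibashi–Oya). *Each choice of a vertex and a reduced word for the longest Weyl element gives an open embedding $(\mathbb C^*)^N\to\mathcal P$, called a chart. These have the following properties.*

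*(a) Each chart identifies $\mathbb R_{>0}^N$ with the positive framed triangles.*

*(b) The right action of $H^3$ multiplies each coordinate by a character.*

*(c) Every finite-dimensional representation $V$ of $G_\mathbb C$ has a basis in which all entries of all $M_{ij}$ are Laurent polynomials with nonnegative coefficients, in every chart.*

For (a) and (b) see [GS, §9] and [IO, §4]. There $\mathcal P$ is the space of triples of flags with pinnings, and the $M_{ij}$ are the basic Wilson lines.

For (c), Theorem 1 of [IO] provides, for a given arc between boundary edges, one basis of $V$ in which its Wilson line has such entries for every decorated triangulation. Apply it to an arc joining opposite sides of a quadrilateral. Gluing is monomial in the coordinates and Wilson lines are multiplicative. So the product of $M_{12}$ on one triangle and $M_{13}$ on another has such entries, in any two charts. Letting either factor tend to $1$ through positive triangles gives (c) for the other factor. Cyclic relabelling gives the remaining four corners.

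For $\mathrm{PGL}_n$, our arguments also work using only the triple-ratio chart of [FG, §9]. There positivity comes from the classical factorization of the $M_{ij}$ into elementary matrices.

We record a consequence.

*(d) Let $V$ be irreducible. On positive triangles each corner matrix has strictly positive diagonal entries. A product of two corner matrices, one in $B^+$ and one in $B^-$, in either order, has all entries strictly positive.*

By (c), it suffices to see that these Laurent polynomials are nonzero. The diagonal entries are nonzero because $M_{ij}$ takes values near $1$. The entries of the product are nonzero because $B^\pm B^\mp$ is dense and $V$ is irreducible.

Fix a chart and use logarithmic coordinates $y\in\mathbb C^N$, so that the positive triangles form $\mathbb R^N$. By (b), replacing each $F_i$ by $F_i\exp a_i$ translates $y$ by a linear function $\tau(a_1,a_2,a_3)$. Framing the ideal triangle $(0,\infty,1)$ by elements of $\mathrm{PSL}_2(\mathbb R)$ and applying $\iota$ gives positive framed triangles. They form an affine subspace $\Pi\subset\mathbb R^N$ with direction $\vec\Pi=\tau((\mathbb Rx)^3)$.

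**Lemma 2.** *There is a complement $\mathcal N$ of $\vec\Pi$ in $\mathbb R^N$ with the following properties. Here $D_t(y_0+\nu)=y_0+t\nu$ for $y_0\in\Pi$ and $\nu\in\mathcal N$, extended to complex arguments.*

1. *At points of $\Pi$ we have $M_{ij}\in S$, and $dM_{ij}\,M_{ij}^{-1}$ maps $\vec\Pi$ into $\mathfrak s$ and $\mathcal N$ into $\mathfrak m$.*
2. *$D_t(y+\tau(a_1,a_2,a_3))=D_ty+\tau(L_ta_1,L_ta_2,L_ta_3)$.*
3. *$M_{i,i+1}(y)=u(y)\exp\beta(y)$, where $u(y)\in U^+$ and $\beta$ is a real affine map with $\beta\circ D_t=L_t\circ\beta$.*

*Proof.* Represent a point of $\Pi$ by frames $F_i\in S$. A tangent vector to $\mathcal P$ is a triple $Y_i=\dot F_iF_i^{-1}$ with $Y_i-Y_{i+1}\in\mathrm{Ad}(F_i)\mathfrak b^+$, modulo the diagonal copy of $\mathfrak g$.

The algebra $\mathfrak b^+$ is the sum of the nonnegative eigenspaces of $\mathrm{ad}\,x$. Hence it is the sum of its intersections with $\mathfrak s$ and $\mathfrak m$, and so is $\mathrm{Ad}(F_i)\mathfrak b^+$. The tangent space therefore splits into two summands. The vectors with all $Y_i\in\mathfrak s$ form $\vec\Pi$. The vectors with all $Y_i\in\mathfrak m$ form a subspace that we call $\mathcal N$.

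Right multiplication by $\exp(\mathbb Rx)^3$ does not change the $Y_i$. It acts by translations and is transitive on $\Pi$. So $\mathcal N$ is the same at every point of $\Pi$.

Part 1 follows from $\dot M_{ij}M_{ij}^{-1}=\mathrm{Ad}(F_i^{-1})(Y_j-Y_i)$. The vector $\tau(a_1,a_2,a_3)$ has $Y_i=\mathrm{Ad}(F_i)a_i$, so $\tau((\ker\phi)^3)\subset\mathcal N$. This gives part 2.

The torus part of $M_{i,i+1}$ is a regular map from $(\mathbb C^*)^N$ to a torus, hence monomial. It lies in $\exp(\mathbb Rx)$ on $\Pi$. So it equals $\exp\beta$ with $\beta$ real affine and $\beta(\Pi)\subset\mathbb Rx$. By part 1, $d\beta(\mathcal N)\subset\ker\phi$. This gives part 3. ∎

## 4. Frames along geodesics

Fix an auxiliary hyperbolic metric on $\Sigma$, with geodesic flow $\varphi_s$. Fix a Hitchin representation $\rho_*$ and a small connected neighbourhood $\mathcal U$ of it in $\mathrm{Hom}(\Gamma,G_\mathbb C)$. We shrink $\mathcal U$ finitely many times in this section. All estimates are uniform in $\rho\in\mathcal U$.

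For $v\in T^1\tilde\Sigma$, let $v^\pm$ be the endpoints of its geodesic, and let $v^\to$ be the endpoint of the perpendicular ray to its right. By (F2) there is a unique frame $F^0(v)$ for $(\xi(v^+),\xi(v^-))$ such that
$$F^0(v)^{-1}\xi(v^\to)\in\exp(\mathsf e)[U^+,U^+]\cdot B^-.$$
For Hitchin $\rho$, the coset $F^0(v)A$ depends only on the oriented geodesic, by continuity. We call its elements *positive frames*.

The element $F^0(v)^{-1}F^0(-v)w$ of the real torus lies in $A$ for Fuchsian $\rho$, hence for all Hitchin $\rho$ by connectedness. Write it as $\exp b(v)$, continue $b$ holomorphically to $\mathcal U$, and set $F(v)=F^0(v)\exp(b(v)/2)$. Since $w\cdot b(-v)=-b(v)$, there is $\theta>0$ such that
$$F(\gamma v)=\rho(\gamma)F(v),\qquad F(-v)=F(v)w,\qquad F(v)^{-1}F(v')=1+O(d(v,v')^\theta),\tag{1}$$
the last estimate holding at bounded distances. The frames $F(v)$ are holomorphic in $\rho$ and positive for real $\rho$. They lie in $S$ when $\rho$ is $\iota$ composed with the holonomy of a point of $\mathcal T$.

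Write $F(\varphi_sv)=F(v)\exp a(v,s)$, with $a$ continuous and $a(v,0)=0$. This is a $\Gamma$-invariant additive cocycle with values in $\mathfrak a_\mathbb C$. It is holomorphic in $\rho$, is Hölder for bounded $s$, and satisfies $a(-v,-s)=w\cdot a(v,s)$. There are $C,\varepsilon_0>0$ with
$$|a(v,s)|\le C(1+s),\qquad \mathrm{Re}\,\alpha_i(a(v,s))\ge2\varepsilon_0s-C\qquad(s\ge0).$$
For $\rho_*$ the second inequality is the Anosov property. It persists nearby because, by the cocycle identity, it can be tested at one large time.

For $t\in[0,1]$, the form $\alpha_i\circ L_t$ is a convex combination of simple roots. So there is a bounded complex neighbourhood $I$ of $[0,1]$ with
$$\mathrm{Re}\,\alpha_i(L_ta(v,s))\ge\varepsilon_0s-C\qquad(t\in I,\ s\ge0).\tag{2}$$

Let $T$ be an ideal triangle. Orient its sides so that $T$ is on their right, and label them cyclically. Let $m_i$ be the unit vector along side $i$ for which $m_i^\to$ is the opposite vertex. Then $(F(m_1),F(m_2),F(m_3))$ is a framed triangle, positive for real $\rho$. Ideal triangles form a compact space modulo $\Gamma$. Hence, in each chart, this framed triangle has logarithmic coordinates $y_T$ that are holomorphic on $\mathcal U$, real for real $\rho$, and bounded independently of $T$.

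## 5. Scaling a representation along a lamination

Let $\lambda$ be the support of a measured lamination, and assume that $\lambda$ is maximal. It then has no closed or isolated leaves. The complementary components of its lift $\tilde\lambda$ are ideal triangles, called *plaques*. Choose a *decoration*: a $\Gamma$-invariant choice of a cyclic labelling and a chart for each plaque. All constants in this section are independent of $\lambda$ and the decoration.

An *arc* is an oriented geodesic segment $k$ with endpoints on two different leaves. For $p\in k\cap\tilde\lambda$, let $v_p$ be the unit tangent to the leaf that points to the left of $k$. The components of $k\setminus\tilde\lambda$ are its *gaps*. They have full measure in $k$ [BS, Bo].

**Lemma 3.** *Let $k$ be an arc of length at most $R$.*

1. *The map $p\mapsto v_p$ is uniformly Lipschitz.*
2. *For each $\epsilon>0$, at most $C_R$ gaps have length in $[\epsilon,2\epsilon]$. Hence the gaps $J$ satisfy $\sum_{|J|\le\epsilon}|J|^\eta\le C_{R,\eta}\,\epsilon^\eta$ for every $\eta>0$.*
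3. *A Hölder function on $k\cap\tilde\lambda$ with equal values at the two ends of each gap is constant.*

*Proof.* Put $k$ on the imaginary axis of the upper half-plane. A leaf with endpoints $-a<0<b$ crosses it at height $\sqrt{ab}$, at an angle $\vartheta$ with $\tan(\vartheta/2)=(a/b)^{\pm1/2}$. Leaves are disjoint, so $a$ and $b$ are both nondecreasing with the height. Thus $\log\tan(\vartheta/2)$ is $1$-Lipschitz. This proves part 1. It also shows that $\sin\vartheta$ varies by a bounded factor along $k$.

A gap $J$ cuts off a corner of its plaque. Normalize the plaque to have vertices $0,1,\infty$, with that corner at $\infty$, and let $Y$ be the height of an endpoint of $J$. Then $J$ lies on a semicircle of radius $Y/\sin\vartheta$, and its height stays comparable to $Y$. Integrating arc length gives $|J|\asymp_R(Y\sin\vartheta)^{-1}$.

So gaps of comparable length have comparable $Y$. If two such gaps cut off corners related by $\gamma\in\Gamma$, then $\gamma$ moves a point of $k$ a bounded distance. There are boundedly many such $\gamma$. Each plaque contains at most one gap, and the number of orbits of corners depends only on $\Sigma$. This proves part 2.

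For part 3, remove the gaps longer than $\epsilon$. There remain $O(|\log\epsilon|)$ segments, each of length $O(\epsilon)$. An $\eta$-Hölder function as in the statement therefore has oscillation $O(\epsilon^\eta|\log\epsilon|)$, which tends to $0$. ∎

Let $\Lambda$ be the set of unit vectors tangent to $\tilde\lambda$. Partition it into *pieces*. A piece consists of the vectors tangent to the boundary of one plaque, or to one leaf that bounds no plaque.

For $t\in I$, each piece carries a map $\Psi$ to $G_\mathbb C$, unique up to left multiplication, such that
$$\Psi(\varphi_sv)=\Psi(v)\exp L_ta(v,s),\qquad\Psi(-v)=\Psi(v)w,\tag{3}$$
and, if the piece comes from a plaque $T$,
$$(\Psi(m_1),\Psi(m_2),\Psi(m_3))\ \text{ is the framed triangle with coordinates } D_ty_T.\tag{4}$$
Put $c_t(v,v')=\Psi(v)^{-1}\Psi(v')$ for $v,v'$ in the same piece. Note that $c_1(v,v')=F(v)^{-1}F(v')$. For a gap $J$ from $p$ to $p'$, write $c_t(J)=c_t(v_p,v_{p'})$.

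**Lemma 4.** *There is $\eta>0$ such that $\|c_t(J)-1\|\le C_R|J|^\eta$ for all $t\in I$ and all gaps with $|J|\le R$.*

*Proof.* Say $J$ joins sides $1$ and $2$; the other cases are identical. Exchanging the two vectors inverts $c_t$, and reversing both conjugates it by $w$. So we may assume that the vectors are $\varphi_sm_1$ and $\varphi_{s'}(-m_2)$.

In the normalized plaque they are based at $ie^s$ and $1+ie^{s'}$. Hence $|s-s'|\le|J|$ and $e^{-s}\le C_R|J|$. Replacing $s'$ by $s$ changes $c_t$ by a factor $1+O(|J|^\theta)$. It therefore suffices to prove a bound $O(e^{-\eta s})$ when $s'=s$. Everything is bounded for bounded $s$, so assume $s$ is large.

Put $a_1=a(m_1,s)$, $a_2=a(-m_2,s)$ and $\delta=\beta(y_T)-a_1+a_2$. By Lemma 2(3),
$$c_t=\exp(-L_ta_1)\,M_{12}(D_ty_T)\exp(L_ta_2)=\big[\exp(-L_ta_1)\,u(D_ty_T)\exp(L_ta_1)\big]\exp(L_t\delta).$$
The element $u(D_ty_T)$ is bounded, so the bracket is $1+O(e^{-\varepsilon_0s})$ by (2).

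Taking $t=1$ and using (1) gives $\exp\delta=1+O(e^{-\theta s})$ throughout $\mathcal U$. The vector $\delta$ is real at $\rho_*$ and continuous on the connected set $\mathcal U$. It is therefore the small logarithm, so $\delta=O(e^{-\theta s})$. The same bound holds for $L_t\delta$. ∎

By Lemmas 3 and 4, the ordered product over the gaps of an arc,
$$P_t(k)=\prod_Jc_t(J),\tag{5}$$
converges absolutely and uniformly on $I\times\mathcal U$, as the limit of its finite subproducts. It is holomorphic, and the derivatives of the subproducts converge to its derivatives. It is multiplicative under subdivision of $k$, and
$$\|P_t(k)-1\|\le C_R|k|^\eta\qquad(|k|\le R).\tag{6}$$

**Proposition 5.** *There is a locally Hölder map $\Psi_t:\Lambda\to G_\mathbb C$ satisfying (3) and (4) on every piece. It is unique up to left multiplication. For an arc $k$ from $p$ to $p'$, it satisfies $\Psi_t(v_p)^{-1}\Psi_t(v_{p'})=P_t(k)$.*

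*Proof.* We omit $t$. For $v,v'$ on the same leaf put $\hat c(v,v')=c(v,v')$. Otherwise choose an arc $k$ from a point $p$ of the first leaf to a point $p'$ of the second, and put
$$\hat c(v,v')=c(v,v_p)\,P(k)\,c(v_{p'},v').$$

*Independence of $k$.* Another such arc $k^*$ crosses the same leaves in the same direction. Sliding along leaves gives a map $z\mapsto z^*$ from $k\cap\tilde\lambda$ to $k^*\cap\tilde\lambda$. The sliding time is Lipschitz, by Lemma 3(1) and transversality. Let $k_z$ and $k^*_{z^*}$ be the initial subarcs ending at $z$ and $z^*$. The function
$$z\mapsto P(k_z)\,c(v_z,v_{z^*})\,P(k^*_{z^*})^{-1}$$
is Hölder by (6). It has equal values at the ends of each gap, because $c$ is a cocycle on each piece. By Lemma 3(3) it is constant. Comparing its values at the two ends of $k$ proves independence.

*The cocycle identity.* Reversing an arc replaces $P(k)$ by $wP(k)^{-1}w$. Hence $\hat c(v',v)=\hat c(v,v')^{-1}$, and the identity $\hat c(v,v')\hat c(v',v'')=\hat c(v,v'')$ is symmetric in the three vectors.

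The identity is clear if two of the three leaves coincide. If one leaf separates the other two, it follows by subdividing an arc. Otherwise, by maximality of $\lambda$, there is a plaque such that the three leaves lie on or beyond its three respective sides. The previous cases then reduce the identity to three vectors on the boundary of that plaque, where $\hat c=c$.

*Conclusion.* Set $\Psi(v)=\hat c(v_0,v)$ for some $v_0\in\Lambda$. Let $v,v'$ be close and on different leaves, and join their base points by an arc. By Lemma 3(1), $(v,v')=\pm(v_p,v_{p'})$, so (6) gives a Hölder estimate. Along a leaf the estimate follows from (3).

If $\Psi'$ is another solution, then $\Psi'\Psi^{-1}$ is locally Hölder and constant on pieces. By Lemma 3(3) it is constant. ∎

Choose $v_0$ to be the vector $m_1$ of some plaque, based in a fixed compact fundamental domain, and normalize $\Psi_t(v_0)=F(v_0)$. By uniqueness there is a homomorphism $\rho^t:\Gamma\to G_\mathbb C$ with
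$$\Psi_t(\gamma v)=\rho^t(\gamma)\Psi_t(v).$$
Uniqueness also gives $\Psi_1=F$, so $\rho^1=\rho$.

Up to factors of $w$ at the two ends, $F(v_0)^{-1}\rho^t(\gamma)F(v_0)$ is the product (5) along the arc joining the base points of $v_0$ and $\gamma v_0$. So $\rho^t(\gamma)$ is holomorphic on $I\times\mathcal U$, real for real arguments, and bounded independently of $\lambda$.

For real $t$ and $\rho$, the conjugacy class $[\rho^t]$ does not depend on the auxiliary metric. To see this, define a map on positive frames over oriented leaves by
$$\hat\Psi(F(v)\exp a)=\Psi_t(v)\exp L_ta.$$
By (3), (4) and Lemma 2(2), it is well defined and satisfies
$$\hat\Psi(F\exp a)=\hat\Psi(F)\exp L_ta,\qquad \hat\Psi(Fw)=\hat\Psi(F)w,$$
and it acts as $D_t$ on every positive framing of every plaque. It is Hölder along Hölder families of frames. By Proposition 5, these properties determine it up to left multiplication. They involve only $\xi$, the decorated lamination, and the orientation and Hölder structure of $\partial\Gamma$.

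We can therefore define a real-analytic vector field on all of $\mathrm{Hit}$ by
$$E_\lambda(\rho)=\text{the average, over the finitely many decorations, of }\ \frac{d}{dt}\Big|_{t=1}[\rho^t].$$
The same characterization shows that a mapping class $f$ carries $E_\lambda$ to $E_{f(\lambda)}$.

Let $\mathcal{ML}^\circ$ be the set of measured laminations with maximal support. For $\mu\in\mathcal{ML}^\circ$ write $E_\mu=E_{\mathrm{supp}\,\mu}$.

**Lemma 6.** *Near each point of $\mathrm{Hit}$, the fields $E_\mu$ extend holomorphically to a common complex neighbourhood, with a common bound. These extensions depend continuously on $\mu\in\mathcal{ML}^\circ$.*

*Proof.* The first assertion follows from the uniform bounds on $\rho^t$ and Cauchy's estimates.

Let $\mu_j\to\mu$. Any Hausdorff limit of the supports is a lamination containing $\mathrm{supp}\,\mu$, so equals it by maximality. The plaques therefore converge, and for large $j$ we can match decorations and base vectors.

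Consider the arc $k$ computing $\rho^t(\gamma)$ and the corresponding arcs $k_j\to k$. Choose finitely many gaps of $k$ with total length greater than $|k|-\epsilon$. They are limits of gaps of $k_j$, and the corresponding factors converge. For large $j$ all other gaps have length less than $\epsilon$. By Lemmas 3 and 4, they change the products by $O(\epsilon^\eta)$. So $\rho^t(\gamma)$ converges, and by Cauchy's estimates so does its derivative. ∎

## 6. All lengths increase

Call a vector field on $\mathrm{Hit}$ *Euler-like* if it vanishes on $\mathcal T$ and its linearization induces the identity on the normal bundle.

**Proposition 7.** *The field $E_\lambda$ is Euler-like. For every $\gamma\ne1$ we have $E_\lambda\ell_\gamma\ge0$, and equality at $\rho$ implies $\mathrm{Jor}\,\rho(\gamma)\in\mathbb Rx$.*

*Proof.* It suffices to treat one decoration. For real $\rho$, Lemma 2(2) shows that each factor in (5) has the form
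$$c_t(J)=M_{ij}(D_ty_J),\qquad y_J\in\mathbb R^N.\tag{7}$$
Here $J$ runs from $p$ on side $i$ to $p'$ on side $j$. The point $y_J$ represents the plaque framed by $F(v_p)$, by $F(-v_{p'})$, and on the third side as in §4.

*Step 1: the linearization.* Suppose $\rho$ is Fuchsian, with frames in $S$. Then all $y_J$ lie in $\Pi$, so $\rho^t=\rho$ and $E_\lambda(\rho)=0$.

Now vary $\rho$ to first order. If $c_1(J)$ has logarithmic derivative $Y_\mathfrak s+Y_\mathfrak m\in\mathfrak s\oplus\mathfrak m$, then by (7) and Lemma 2(1), $c_t(J)$ has logarithmic derivative $Y_\mathfrak s+tY_\mathfrak m$. The unperturbed factors and $w$ lie in $S$, which preserves the splitting. So the same relation holds for their products.

Hence the differential of $[\rho]\mapsto[\rho^t]$ is $\mathrm{id}\oplus t\,\mathrm{id}$ on $H^1(\Gamma,\mathfrak s)\oplus H^1(\Gamma,\mathfrak m)$. Differentiating in $t$ shows that $E_\lambda$ is Euler-like.

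*Step 2: positivity.* Let $\rho$ be any Hitchin representation. The axis of $\gamma$ is not a leaf, so it crosses $\tilde\lambda$ at some point $p$. Let $k$ run from $p$ to $\gamma p$. Then $P(t):=P_t(k)$ is conjugate to $\rho^t(\gamma)$.

The product contains factors from both $B^+$ and $B^-$. Otherwise $\rho(\gamma)$ would fix $\xi(v_p^+)$ or $\xi(v_p^-)$. Then $\gamma$ would fix an endpoint of a geodesic crossing its axis, which is impossible.

Let $V$ be a nontrivial irreducible representation with the basis of Proposition 1, and let $t\in[0,1]$. All factors have nonnegative entries and, by (d), positive diagonals. Absolutely convergent products of such factors also have positive diagonals. Therefore $P(t)$ dominates, entry by entry, a positive multiple of a product of two factors of opposite type. By (d), all entries of $P(t)$ are positive. Its spectral radius $\sigma(t)$ is thus a simple dominant eigenvalue, analytic in $t$. Since $\det P(t)=1$, we have $\sigma(t)>1$.

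*Step 3: convexity.* By (7), the entries of a finite subproduct are nonnegative combinations of real exponential functions of $t$. Let $t$ be the midpoint of $t_0,t_1\in[0,1]$. Applying the Cauchy–Schwarz inequality and passing to the limit gives
$$P_{ab}(t)\le\sqrt{P_{ab}(t_0)P_{ab}(t_1)}.$$
Let $z^0,z^1$ be positive eigenvectors of $P(t_0),P(t_1)$, and put $z_a=\sqrt{z^0_az^1_a}$. Then
$$(P(t)z)_a\le\sum_b\sqrt{P_{ab}(t_0)z^0_b}\,\sqrt{P_{ab}(t_1)z^1_b}\le\sqrt{\sigma(t_0)\sigma(t_1)}\;z_a.\tag{8}$$
Pairing with a positive left eigenvector of $P(t)$ gives $\sigma(t)^2\le\sigma(t_0)\sigma(t_1)$. So $\log\sigma$ is convex.

Suppose $\log\sigma$ is affine on $[0,1]$. Then equality holds in (8) in every row, for $t_0=0$ and $t_1=1$. So the two stochastic matrices
$$\Big(\frac{P_{ab}(j)\,z^j_b}{\sigma(j)\,z^j_a}\Big)_{a,b},\qquad j=0,1,$$
have proportional rows, and therefore coincide. Taking determinants gives $\sigma(0)=\sigma(1)$.

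*Step 4: the derivative at $0$.* Choose irreducible representations $V_i$ of $G_\mathbb C$ whose highest weights $\chi_i$ are positive multiples of the fundamental weights. Write $\phi=\sum n_i\chi_i$, with real $n_i>0$, and let $\sigma_i$ be the spectral radius in $V_i$. By Step 3,
$$\psi(t):=\phi(\mathrm{Jor}\,P(t))=\sum_i n_i\log\sigma_i(t)$$
is convex on $[0,1]$.

By (7) and Lemma 2(1), at $t=0$ every factor lies in $S$ and has logarithmic $t$-derivative in $\mathfrak m$. Hence
$$P(0)\in S,\qquad Y:=P'(0)P(0)^{-1}\in\mathfrak m.$$
Since $\sigma_i(0)>1$, the element $P(0)$ is hyperbolic. After conjugating by an element of $S$, we may assume $P(0)=\exp(lx)$ with $l>0$. Let $Y_\mathfrak a$ be the Cartan component of $Y$. First-order perturbation of the highest eigenvalue gives $(\log\sigma_i)'(0)=\chi_i(Y_\mathfrak a)$. Therefore
$$\psi'(0)=\phi(Y_\mathfrak a)=\frac{\kappa(Y,x)}{\kappa(x,x)}=0.$$
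By convexity $\psi'(1)\ge0$, which is the asserted inequality.

If $\psi'(1)=0$, then $\psi$ is constant, so each convex summand $\log\sigma_i$ is affine. By Step 3, $\sigma_i(1)=\sigma_i(0)$ for all $i$. Thus $\mathrm{Jor}\,\rho(\gamma)=\mathrm{Jor}\,P(0)=lx$. ∎

## 7. The canonical vector field

For a fixed large $s_0$, put $f_\rho(v)=\phi(a(v,s_0))/s_0$. This is a Hölder function on $T^1\Sigma$ whose real part is bounded below by a positive constant. By Cauchy's estimates it depends holomorphically on $\rho\in\mathcal U$ in a Hölder norm. For real $\rho$, its integral over the closed geodesic $\gamma$ is $\ell_\gamma(\rho)$.

Integrate $f_\rho$ against the product of arc length and a transverse measure $\mu$, averaged over the two orientations. This gives the unique continuous homogeneous extension $\ell_\mu(\rho)$ of length from simple closed curves to measured laminations. It is holomorphic on $\mathcal U$, and its real part is at least a fixed positive multiple of the hyperbolic length of $\mu$.

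The Thurston measure $d\mu$ on the space of measured laminations is locally finite, homogeneous and $\mathrm{Mod}$-invariant, and $\mathcal{ML}^\circ$ has full measure. Define
$$E(\rho)=\frac{\int E_\mu(\rho)\,e^{-\ell_\mu(\rho)}\,d\mu}{\int e^{-\ell_\mu(\rho)}\,d\mu}.$$
By homogeneity, this is just the mean of $E_\mu(\rho)$ over the unit ball $\{\mu:\ell_\mu(\rho)\le1\}$.

By Lemma 6 and dominated convergence, $E$ is real-analytic. It is $\mathrm{Mod}$-invariant by construction. Every $E_\mu$ vanishes on $\mathcal T$, so the linearization of $E$ is the mean of their linearizations. Hence $E$ is Euler-like. By Proposition 7 and (F4), $E\ell_\gamma\ge0$ for all $\gamma$, and at each point outside $\mathcal T$ the inequality is strict for some $\gamma$.

We now change time to make the field complete. For $\zeta\in T_\rho\mathrm{Hit}$, let $h(\zeta)$ be the critical exponent in $s$ of the series
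$$\sum_{[\gamma]}\exp\big(\zeta\ell_\gamma-s\,\ell_\gamma(\rho)\big),$$
taken over primitive conjugacy classes. Equivalently, $h(\zeta)$ is the unique zero of $s\mapsto\mathrm{Pr}(\zeta f-sf_\rho)$, where $\mathrm{Pr}$ is topological pressure for the geodesic flow.

Pressure is analytic on Hölder functions, and this function of $s$ has negative derivative [PP]. So $h$ is real-analytic on $T\mathrm{Hit}$. The series shows that $h$ is $\mathrm{Mod}$-invariant. The variational principle, applied to a periodic orbit, gives
$$\zeta\ell_\gamma\le h(\zeta)\,\ell_\gamma(\rho).\tag{9}$$
If $\zeta\ell_\gamma\ge0$ for all $\gamma$, then $h(\zeta)\ge h(0_\rho)>0$. For $\rho\in\mathcal T$ we have $h(0_\rho)=1$.

Set
$$W=E/h(E).$$
This field is real-analytic, $\mathrm{Mod}$-invariant and Euler-like. It satisfies
$$0\le W\ell_\gamma\le\ell_\gamma\ \text{ for all }\gamma,\qquad\{\rho:\ W\ell_\gamma(\rho)=0\text{ for all }\gamma\}=\mathcal T.\tag{10}$$

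**Lemma 8.** *A smooth vector field satisfying (10) is complete, and each of its backward orbits accumulates at a point of $\mathcal T$.*

*Proof.* Along an orbit $\rho(s)$ we have $\ell_\gamma(\rho(s))\le e^{\max(s,0)}\ell_\gamma(\rho(0))$. By (F3), the orbit exists for all time and its backward half is relatively compact.

Each $\ell_\gamma$ is monotone along the orbit, so it is constant on the backward limit set. That set is nonempty and invariant under the flow. Hence all $W\ell_\gamma$ vanish on it, and it lies in $\mathcal T$. ∎

**Lemma 9.** *Let $W$ be a complete Euler-like field, each of whose backward orbits accumulates at a point of $\mathcal T$. Then there is a unique diffeomorphism $\Theta:\mathcal Q\to\mathrm{Hit}$ that satisfies (i) and carries the radial vector field to $W$. It is analytic if $W$ is, and it depends smoothly on parameters.*

*Proof.* Take local coordinates $(z,y)$ with $\mathcal T=\{y=0\}$. Then $W=(W_1,\,y+W_2)$, where $W_1=O(|y|)$ and $W_2=O(|y|^2)$. For a curve $c(u)=(z(u),u\nu(u))$, the equation $uc'(u)=W(c(u))$ becomes
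$$z'=u^{-1}W_1(z,u\nu),\qquad\nu'=u^{-2}W_2(z,u\nu).$$
The right sides extend smoothly across $u=0$, and analytically if $W$ is analytic.

So for each normal vector $q$ there is a unique smooth solution $c_q$ that starts at the base point of $q$ with normal velocity $q$. By completeness it extends to all $u\ge0$. Uniqueness gives $c_{rq}(u)=c_q(ru)$ for $r\ge0$.

Put $\Theta(q)=c_q(1)$, which is the only possible choice. This map has the stated regularity, satisfies (i), and intertwines multiplication by $e^s$ with the flow of $W$.

By (i), $\Theta$ is a local diffeomorphism near the zero section, hence everywhere by the intertwining property. It is injective, because the backward orbit of $\Theta(q)$ determines $c_q$ and so $q$. Its image is open, invariant under the flow, and contains $\mathcal T$. Every backward orbit therefore meets the image, so $\Theta$ is onto. ∎

## 8. Proofs of the main results

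**Proof of Theorem A.** Apply Lemmas 8 and 9 to $W$. The resulting diffeomorphism $\Theta$ is real-analytic and satisfies (i). It satisfies (ii) by (10). It is equivariant because $W$ is invariant and $\Theta$ is unique. It depends on no reference data because $W$ does not.

Let $\Theta'$ be another equivariant diffeomorphism satisfying (i) and (ii), and let $W'$ be the image of the radial field under $\Theta'$. Then $W'$ is complete, invariant and Euler-like, and $W'\ell_\gamma\ge0$ for all $\gamma$. Join $W'$ to $W$ by the two paths
$$W'_r=\frac{W'}{1-r+r\,h(W')}\qquad\text{and}\qquad(1-r)W'_1+rW,\qquad r\in[0,1].$$
All these fields are invariant and Euler-like, and no length decreases along them.

On the first path, (9) gives $W'_r\ell_\gamma\le\ell_\gamma/r$ for $r>0$. So $W'_r$ is complete, as in Lemma 8, and it has the same orbits as $W'$. On the second path, (10) holds for $r>0$. Lemma 9 therefore applies to every field on both paths, and it gives the isotopy. ∎

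**Proof of Theorem B.** Nolte [N] proves that $\hat{\mathcal T}^n$ is canonically and equivariantly diffeomorphic to the bundle over $\mathcal T$ of tuples $(\mu_3,\dots,\mu_n)$ of harmonic higher Beltrami differentials. Here harmonic means that $q_k=\bar\mu_k\,g_X^{k-1}$ is a holomorphic $k$-differential, where $g_X$ is the hyperbolic metric of $X$. The required diffeomorphism is
$$[X,\mu_3,\dots,\mu_n]\longmapsto\Theta(X,q_3,\dots,q_n).\qquad∎$$

**Proof of Corollary C.** The Petersson product identifies $\mathcal Q$ equivariantly, as a real bundle, with the holomorphic bundle $\mathcal Q^*$. The total space of $\mathcal Q^*$ carries invariant Kähler metrics for which the zero section is totally geodesic with the Weil–Petersson metric ([KZ, L3]; see also [N, Theorem 1.2]). Transport these structures by $\Theta$. The forgetful map drops the differential of top degree. ∎

**Proof of Corollary D.** Compare $u=0$ and $u=1$ in (ii). ∎

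## References

[Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

[BS] J. Birman, C. Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).

[Bo] F. Bonahon, *Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form*, Ann. Fac. Sci. Toulouse 5 (1996).

[BD] F. Bonahon, G. Dreyer, *Hitchin characters and geodesic laminations*, Acta Math. 218 (2017).

[BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).

[BLM] H. Bursztyn, H. Lima, E. Meinrenken, *Splitting theorems for Poisson and related structures*, J. Reine Angew. Math. 754 (2019).

[C] S. Chatzimarkou, *A counterexample on the main flatness conjecture for $\mathrm{SL}_n(\mathbb C)$-Fock bundles*, arXiv:2611.14847.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

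[FT] V. Fock, A. Thomas, *Higher complex structures*, Int. Math. Res. Not. 2021, no. 20.

[GS] A. Goncharov, L. Shen, *Quantum geometry of moduli spaces of local systems and representation theory*, arXiv:1904.10491.

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[Gu] S. Gupta, *Length-convexity and domination for Hitchin representations*, arXiv:2610.24606.

[H] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).

[IO] T. Ishibashi, H. Oya, *Wilson lines and their Laurent positivity*, arXiv:2011.14260.

[KZ] I. Kim, G. Zhang, *Kähler metric on the space of convex real projective structures on surface*, J. Differential Geom. 106 (2017).

[Ki] J. F. C. Kingman, *A convexity property of positive matrices*, Quart. J. Math. 12 (1961).

[KRT] G. Kydonakis, C. Reid, A. Thomas, *Fock bundles and Hitchin components*, arXiv:2310.04377.

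[L1] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[L2] F. Labourie, *Flat projective structures on surfaces and cubic holomorphic differentials*, Pure Appl. Math. Q. 3 (2007).

[L3] F. Labourie, *Cyclic surfaces and Hitchin components in rank 2*, Ann. of Math. 185 (2017).

[LW] F. Labourie, R. Wentworth, *Variations along the Fuchsian locus*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[LZ] G.-S. Lee, T. Zhang, *Collar lemma for Hitchin representations*, Geom. Topol. 21 (2017).

[Lo] J. Loftin, *Affine spheres and convex $\mathbb{RP}^n$-manifolds*, Amer. J. Math. 123 (2001).

[M] V. Marković, *Non-uniqueness of minimal surfaces in a product of closed Riemann surfaces*, Geom. Funct. Anal. 32 (2022).

[N] A. Nolte, *Canonical maps from spaces of higher complex structures to Hitchin components*, arXiv:2204.04732.

[Pa] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).

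[PP] W. Parry, M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).

[SS] N. Sagman, P. Smillie, *Unstable minimal surfaces in symmetric spaces of non-compact type*, arXiv:2208.04885.

[Sa] A. Sambarino, *Infinitesimal Zariski closures of positive representations*, arXiv:2012.10276.

[T] N. Tholozan, *Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\mathbb R)$*, Duke Math. J. 166 (2017).
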